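\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\newtheorem*{notations}{Notations}

\newcommand{\g}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fo}{\mathfrak o}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
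\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\soc}{soc}

\title{The injectivity theorem for standard modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every connected reductive $p$-adic group, the wave front set of a subrepresentation of a standard module consists of distinguished nilpotent orbits. Hence every standard module embeds in a finite sum of generalized Whittaker spaces attached to distinguished orbits. This extends the injectivity theorem of Jacquet and Shalika from $GL_n$ to all reductive groups and their finite central covers, with no genericity assumption. For symplectic and split odd orthogonal groups, we also determine exactly which generic standard modules embed in the ordinary Whittaker space.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $G$ be a connected reductive group over a non-Archimedean local field $F$ of characteristic zero. Let $P=MU_P$ be a standard parabolic subgroup, $\tau$ an irreducible tempered representation of $M$, and $\nu$ an element of the positive Weyl chamber $(a_M^*)^+$. The Langlands classification describes the irreducible quotients of the standard module $I_P^G(\tau_\nu)$. This paper is about its subrepresentations.

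For $G=GL_n(F)$, Jacquet and Shalika \cite{JS} proved that a standard module embeds in the space of Whittaker functions. Equivalently, all its irreducible subrepresentations are generic. Casselman and Shahidi \cite{CS} named this property \emph{injectivity} and studied it for $G$ quasi-split and $\tau$ generic. Examples of Tadi\'c, reported in \cite{CS}, show that it fails for other groups. This led them to the weaker Generalized Injectivity Conjecture: the generic subquotient is one of the subrepresentations. After the case of cuspidal $\tau$ in \cite{CS} and the work of Hanzer \cite{Han} on classical groups, Dijols \cite{Di} proved that conjecture for all groups with root system of classical type, and Solleveld \cite{So} for all quasi-split groups.

These theorems exhibit one subrepresentation of a generic standard module. They leave two questions open.
\begin{enumerate}[label=(\Alph*)]
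\item What property do \emph{all} subrepresentations of \emph{all} standard modules share? In other words, what is the theorem of Jacquet and Shalika for a general group?
\item Which generic standard modules satisfy injectivity in its original form?
\end{enumerate}
We answer (A) for every reductive group, and (B) for symplectic and split odd orthogonal groups.

\subsection{}
The answer to (A) is expressed with nilpotent orbits. To a nilpotent $G$-orbit $\cO$ in the Lie algebra $\g$ one attaches a unipotent subgroup $U_\cO$ and a character $\psi_\cO$ of it (see Subsection \ref{sec:GW}). The coinvariants $\pi_\cO$ of a representation $\pi$ under $(U_\cO,\psi_\cO)$ form its \emph{generalized Whittaker quotient}. The regular orbits of a quasi-split group give the usual Whittaker data.

For $\pi$ of finite length, the \emph{wave front set} $\WF(\pi)$ is the set of maximal orbits in the local character expansion of $\pi$. An orbit is \emph{distinguished} (over $F$) if it does not meet the Lie algebra of any Levi factor of a proper $F$-parabolic subgroup. For $GL_n$, only the regular orbit is distinguished.

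\subsection{}
Here is our main result.

\begin{thm}[Injectivity theorem]\label{thm:main}
Let $G$ be any connected reductive group over $F$. Let $\tau$ be any irreducible tempered representation of $M$, and let $\nu$ lie in the closure of $(a_M^*)^+$.
\begin{enumerate}
\item If $\pi$ is an irreducible subrepresentation of $I_P^G(\tau_\nu)$, then every orbit in $\WF(\pi)$ is distinguished.
\item There are distinguished orbits $\cO_1,\dots,\cO_r$ and an embedding
$$I_P^G(\tau_\nu)\hookrightarrow\bigoplus_{i=1}^r\Ind_{U_{\cO_i}}^G(\psi_{\cO_i}).$$
\end{enumerate}
The same holds for finite central covers of $G$.
\end{thm}

There is no condition on the residual characteristic. For $GL_n(F)$ we recover the theorem of Jacquet and Shalika, and we obtain it as well for inner forms and covers of $GL_n$ (Corollary \ref{cor:typeA}).

When $P=G$, part (1) is a statement on tempered representations. M\oe glin \cite{Moe} proved it for classical groups, and Gomez, Gourevitch and Sahi \cite{GGS} for cuspidal representations of any group. Harris \cite{Har} proved the analogue for tempered representations of real groups. For classical groups and generic $L$-parameters, Jiang, Liu and Zhang \cite{JLZ} found the same property for their arithmetic wave front sets. A subrepresentation of a standard module, however, need not be tempered or unitary, and its exponents can be arbitrarily negative. The proof therefore has to use the embedding itself.

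Theorem \ref{thm:main} comes from a statement on all the Whittaker quotients of the induced module. Let $y\in\cO$, and let $z$ be an $F$-rational cocharacter of $G$ centralizing an $\mathfrak{sl}_2$-triple through $y$. Then $z(F^\times)$ acts on $\pi_\cO$. After conjugation, $z$ takes values in the maximal split torus $A_0$. Write $\g^y$ for the centralizer of $y$ and $\g^y(j)$ for its subspace of $z$-weight $j$. For $\eta\in a_M^*$, put
$$\kappa(y,z)=\frac12\sum_{j\in\Z}|j|\dim\g^y(j),\qquad
\operatorname{osc}(\eta,z)=\max_{w,w'\in W}\pair{\eta}{wz-w'z}.$$

\begin{thm}\label{thm:torsion}
Let $\tau$ be irreducible and tempered, and let $\nu=\nu_0+\eta$ with $\nu_0$ in the closure of $(a_M^*)^+$ and $\eta\in a_M^*$. Let $\varpi$ be a uniformizer. If $z(\varpi)$ has an eigenvector in $I_P^G(\tau_\nu)_\cO$, then
$$\kappa(y,z)\le\operatorname{osc}(\eta,z).$$
In particular, if $\eta=0$ and $z$ is not central, $I_P^G(\tau_\nu)_\cO$ is a torsion-free $\C[z(\varpi)^{\pm1}]$-module.
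\end{thm}

The answer to (B) uses the usual notation for classical groups, recalled in Section \ref{sec:classical}.

\begin{thm}\label{thm:classical}
Let $G$ be $Sp_{2n}(F)$ or the split group $SO_{2n+1}(F)$. Consider a standard module
$$I=\delta_{\rho_1}[a_1,b_1]\times\dots\times\delta_{\rho_k}[a_k,b_k]\rtimes\tau,\qquad a_1+b_1\ge\dots\ge a_k+b_k>0,$$
where $\tau$ is tempered and generic, with Langlands parameter $\phi$. All irreducible subrepresentations of $I$ are generic if and only if the following condition holds.
\begin{enumerate}[label=\textup{(J)}]
\item Whenever $b_i\le0$, $2b_i\in\Z$, and $\rho_i\boxtimes S_{1-2b_i}$ is self-dual of the same type as $\phi$, the parameter $\phi$ contains $\rho_i\boxtimes S_{2x+1}$ for some $x\in\{-b_i,-b_i+1,\dots,a_i\}$.
\end{enumerate}
\end{thm}

\subsection{}
Let us describe the proofs and the plan of the paper. Section \ref{sec:prelim} recalls the results we rely on. A cocharacter $z$ defines two opposite parabolic subgroups $Q$ and $\overline Q$, and two normalized Hecke operators $T_+$ and $T_-$. We study their \emph{common} eigenvectors.

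In Section \ref{sec:hecke} we show that, on a standard module, the product of the two eigenvalues has absolute value at most $1$. Otherwise the eigenvector would vanish on a closed union of $Q$-orbits and on a closed union of $\overline Q$-orbits in $P\backslash G$. What remains is the stable locus, in the sense of geometric invariant theory, for the action of $z$ and the line bundle $\nu$. The action of $z$ on this locus is proper, so it supports no eigenvector.

In Section \ref{sec:lift} we lift an eigenvector of $z(\varpi)$ in $\pi_\cO$ to a common eigenvector of $T_\pm$ for which the product of the eigenvalues is $q^{\kappa(y,z)}$. For this we approximate $(U_\cO,\psi_\cO)$ by characters of compact open subgroups, a method due to Rodier \cite{Ro2} and M\oe glin--Waldspurger \cite{MW}. Theorems \ref{thm:torsion} and \ref{thm:main} follow in Section \ref{sec:proof}.

Theorem \ref{thm:classical} is proved in Section \ref{sec:classical}. Only that section uses the Generalized Injectivity Conjecture, which we do not reprove, and the classification of tempered representations.

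\begin{notations}
We write $\fo$ for the ring of integers of $F$ and $q$ for the cardinality of its residue field. We fix a character $\psi$ of $F$ which is trivial on $\fo$ but not on $\varpi^{-1}\fo$. Representations are smooth and complex. Compact groups carry the Haar measure of mass one. Eigenvectors are non-zero.
\end{notations}

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic objects}
We identify algebraic groups with their groups of $F$-points. Fix a minimal parabolic subgroup and a maximal split torus $A_0$ in it, with Weyl group $W$. Put $a_M^*=\mathrm{Rat}(M)\otimes\R$. An element $\nu=\sum s_i\chi_i$ of $a_M^*$ defines the twist $\tau_\nu=\tau\otimes\prod|\chi_i|^{s_i}$. We call $\nu$ \emph{dominant} if it lies in the closure of $(a_M^*)^+$.

Induction and Jacquet functors are normalized. Thus $I_P^G(\tau_\nu)$ consists of the smooth functions with $f(mug)=\delta_P^{1/2}(m)\tau_\nu(m)f(g)$, and $G$ acts by right translation. We view the support of $f$ as a compact open subset of $\cX=P\backslash G$.

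Let $z$ be a cocharacter of $A_0$ and put $\gamma=z(\varpi)$. For an algebraic representation $V=\bigoplus_jV(j)$ of the torus $z(\mathbb G_m)$, decomposed by weights, we set
$$\|V\|=\sum_j|j|\dim V(j).$$
Let $Q=LN$ and $\overline Q=L\overline N$ be the parabolic subgroups with $\mathrm{Lie}(L)=\g(0)$ and $\mathrm{Lie}(N)=\bigoplus_{j>0}\g(j)$. Conjugation by $\gamma$ contracts $N$, and
\begin{equation}\label{eq:delta}
\delta_Q(\gamma)=\delta_{\overline Q}(\gamma^{-1})=q^{-\|\g\|/2}.
\end{equation}

\subsection{Exponents of induced representations}
Let $I=I_P^G(\tau_\nu)$, with $\tau$ irreducible tempered and $\nu\in a_M^*$ arbitrary. If $Y\subset\cX$ is a closed union of $Q$-orbits, the restrictions to $Y$ of the elements of $I$ form a representation $I(Y)$ of $Q$. Its Jacquet module is $r_Q(I(Y))=I(Y)_N\otimes\delta_Q^{-1/2}$.

\begin{lemma}\label{lem:exp}
If $\lambda$ is an eigenvalue of $\gamma$ on $r_Q(I(Y))$, there is $w\in W$ with $P\backslash PwQ\subset Y$ and $|\lambda|\le q^{-\pair{\nu}{wz}}$.
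\end{lemma}

\begin{proof}
By the Geometric Lemma \cite[Theorem 5.2]{BZ}, $r_Q(I(Y))$ has a finite filtration indexed by the orbits $P\backslash PwQ\subset Y$, with graded pieces
$$I^L_{L\cap w^{-1}Pw}\bigl(w^{-1}\cdot r^M_{M\cap wQw^{-1}}(\tau_\nu)\bigr).$$
The element $\gamma$ is central in $L$. It acts on this piece through the action of $(wz)(\varpi)$ on $r^M_{M\cap wQw^{-1}}(\tau_\nu)$. Now $M\cap wQw^{-1}$ is the parabolic subgroup of $M$ defined by $wz$. By Casselman's temperedness criterion \cite[Proposition III.2.2]{Wa}, the eigenvalues of $(wz)(\varpi)$ on $r^M_{M\cap wQw^{-1}}(\tau)$ have absolute value at most $1$. The twist by $\nu$ multiplies them by $q^{-\pair{\nu}{wz}}$.
\end{proof}

\subsection{Generalized Whittaker quotients}\label{sec:GW}
Fix a non-degenerate invariant symmetric bilinear form $B$ on $\g$. Let $y$ belong to a nilpotent orbit $\cO$, and choose an $\mathfrak{sl}_2$-triple $(y',h,y)$ with $[h,y]=-2y$. For $y=0$ we take the zero triple. Let $\g_i$ be the $i$-eigenspace of $\operatorname{ad}h$. The alternating form
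$$\omega(X,X')=B(y,[X,X'])$$
has radical $\g^y\subset\g_{\le0}$, pairs $\g_i$ with $\g_{2-i}$, and is non-degenerate on $\g_1$. Choose a decomposition $\g_1=\fl\oplus\fl'$ into Lagrangian subspaces and put
$$\fu=\fl\oplus\g_{\ge2},\qquad\fv=\fl'\oplus\g_{\le0}.$$
Then $\g=\fu\oplus\fv$, the form $\omega$ vanishes on $\fu$ and on $\fv$, and $\fu$ maps isomorphically onto a Lagrangian subspace of $\g/\g^y$. We set
$$U_\cO=\exp\fu,\qquad\psi_\cO(\exp X)=\psi(B(y,X)).$$
For a representation $\pi$, let $\pi_\cO$ be its largest quotient on which $U_\cO$ acts by $\psi_\cO$. The functor $\pi\mapsto\pi_\cO$ is exact. Up to isomorphism it does not depend on the choices made \cite[Section 2]{GGS}.

\begin{thm}[\cite{MW}; \cite{Va} for $p=2$; \cite{Pa} for covers]\label{thm:MW}
Let $\pi$ be irreducible and $\cO\in\WF(\pi)$. Then $\pi_\cO$ is non-zero and finite-dimensional.
\end{thm}

Here the Fourier transform in the character expansion is normalized compatibly with $B$ and $\psi$. Another normalization multiplies the orbits by scalars, which preserves the property of being distinguished.

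If $z$ centralizes the triple, we always take $\fl$ and $\fl'$ stable under $z$. This is possible: put the positive weight spaces of $\g_1$ in $\fl$, put the negative ones in $\fl'$, and polarize the weight zero part. Then $z(F^\times)$ normalizes $(U_\cO,\psi_\cO)$ and acts on $\pi_\cO$. Moreover $\g\cong\g^y\oplus\fu\oplus\fu^*$ under $z$, so that
\begin{equation}\label{eq:kappa}
\kappa(y,z)=\tfrac12\|\g^y\|=\tfrac12\|\g\|-\|\fu\|.
\end{equation}
Each $\g(j)$ is a module for the triple. If it is non-zero, it therefore meets $\g^y$ non-trivially. Hence
\begin{equation}\label{eq:pos}
\kappa(y,z)>0\quad\text{if $z$ is not central.}
\end{equation}

\section{Opposite Hecke operators on a standard module}\label{sec:hecke}

In this section $z$ is any cocharacter of $A_0$, and $\nu=\nu_0+\eta$ with $\nu_0$ dominant.

\subsection{A monotone function on the flag variety}
For $x=Pg\in\cX$, define
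$$m_+(x)=\pair{\nu_0}{wz}\ \text{ if }g\in PwQ,\qquad m_-(x)=\pair{\nu_0}{w'z}\ \text{ if }g\in Pw'\overline Q.$$
The next lemma is a form of the Hilbert--Mumford criterion for a one-dimensional torus \cite[Chapter 2]{MFK}. It is the only place where dominance is used.

\begin{lemma}\label{lem:git}
Let $t\in\R$.
\begin{enumerate}
\item The sets $Y_+=\{x: m_+(x)\ge t\}$ and $Y_-=\{x: m_-(x)\le t\}$ are closed in $\cX$.
\item If $C\subset\cX$ is compact and disjoint from $Y_+\cup Y_-$, then $C\gamma^k\cap C=\emptyset$ for all large $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The closed chamber is a rational polyhedral cone, so $\nu_0=\sum_is_i\chi_i$ with $s_i\ge0$ and $\chi_i\in\mathrm{Rat}(M)$ dominant. Over a finite extension of $F$ splitting $G$, let $V_i$ be the irreducible algebraic representation of highest weight $\chi_i$. Its highest weight vector $v_i$ satisfies $pv_i=\chi_i(p)v_i$ for $p\in P$. Let $|\cdot|$ be the sup norm on $V_i$ for a basis of weight vectors of $z$, the absolute value being extended from $F$. Define a continuous function on $\cX$ by
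$$\Phi(Pg)=\sum_is_i\log_q\frac{|\gamma^{-1}g^{-1}v_i|}{|g^{-1}v_i|}.$$
Write $g^{-1}v_i=\sum_ju_{ij}$ with $u_{ij}\in V_i(j)$. The function
$$k\longmapsto\log_q|\gamma^{-k}g^{-1}v_i|=\max_j\,\bigl(kj+\log_q|u_{ij}|\bigr)$$
is convex. Its slope is the least $j$ with $u_{ij}\ne0$ for $k\ll0$, and the greatest such $j$ for $k\gg0$.

The vector $w^{-1}v_i$ has weight $\pair{\chi_i}{wz}$, and $Q$ preserves the subspaces $\bigoplus_{j\ge j_0}V_i(j)$. So for $g\in PwQ$ the least $j$ is $\pair{\chi_i}{wz}$. In the same way, for $g\in Pw'\overline Q$ the greatest $j$ is $\pair{\chi_i}{w'z}$. It follows that $k\mapsto\Phi(x\gamma^k)$ is non-decreasing, and that
$$m_+(x)=\inf_{k\in\Z}\Phi(x\gamma^k),\qquad m_-(x)=\sup_{k\in\Z}\Phi(x\gamma^k).$$
This gives (1). In (2), compactness and monotonicity provide $k_0$ such that
$$\Phi(x\gamma^{-k_0})<t<\Phi(x\gamma^{k_0})\quad\text{for all }x\in C.$$
If $x$ and $x\gamma^k$ both lie in $C$, then $\Phi(x\gamma^{k-k_0})<\Phi(x\gamma^{k_0})$, and so $k<2k_0$.
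\end{proof}

\subsection{The inequality between the two eigenvalues}

\begin{dfn}\label{def:two}
Let $\pi$ be a representation of $G$. A non-zero vector $f\in\pi$ is a \emph{two-sided eigenvector} for $z$, with eigenvalues $(\lambda_+,\lambda_-)$, if there are compact open subgroups $K_+\subset N$ and $K_-\subset\overline N$ fixing $f$, such that $\gamma^{\pm1}K_\pm\gamma^{\mp1}\subset K_\pm$ and
$$T_\pm f=\lambda_\pm f,\qquad\text{where}\quad T_\pm=\delta_Q(\gamma)^{-1/2}\int_{K_\pm}\pi(n\gamma^{\pm1})\,dn.$$
\end{dfn}

The operator $T_+$ is the one Casselman uses to lift Jacquet modules \cite[Section 4]{Ca}. It is defined on any smooth representation of $Q$, and it induces the action of $\gamma$ on $r_Q$. For $k\ge1$,
\begin{equation}\label{eq:power}
T_+^k=\delta_Q(\gamma)^{-k/2}\int_{K_+}\pi(n\gamma^k)\,dn
=\delta_Q(\gamma)^{-k/2}\,\pi(\gamma^k)\int_{\gamma^{-k}K_+\gamma^k}\pi(n)\,dn.
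\end{equation}

\begin{prop}\label{prop:ineq}
If $I=I_P^G(\tau_\nu)$ contains a two-sided eigenvector for $z$ with eigenvalues $(\lambda_+,\lambda_-)$, then $|\lambda_+\lambda_-|\le q^{\operatorname{osc}(\eta,z)}$.
\end{prop}

\begin{proof}
Suppose that $f$ is such a vector and that the inequality fails. Write $|\lambda_+|=q^{-t_+}$ and $|\lambda_-|=q^{t_-}$. Let $\eta_{\min}$ and $\eta_{\max}$ be the extreme values of $\pair{\eta}{wz}$ for $w\in W$. Then $t_--t_+>\eta_{\max}-\eta_{\min}$, so we can choose $t$ with
$$t_+-\eta_{\min}<t<t_--\eta_{\max}.$$
Let $Y_\pm$ be the closed sets of Lemma \ref{lem:git}.

We first show that $f$ vanishes on $Y_+$. An orbit $P\backslash PwQ\subset Y_+$ satisfies $\pair{\nu}{wz}\ge t+\eta_{\min}>t_+$. By Lemma \ref{lem:exp}, $\lambda_+$ is not an eigenvalue of $\gamma$ on $r_Q(I(Y_+))$. The restriction $f'\in I(Y_+)$ of $f$ satisfies $T_+f'=\lambda_+f'$, so its image in the Jacquet module is zero. Therefore the average of $f'$ over any large compact open subgroup of $N$ is zero. The groups $\gamma^{-k}K_+\gamma^k$ exhaust $N$, so \eqref{eq:power} gives $\lambda_+^kf'=T_+^kf'=0$ for large $k$. Thus $f'=0$.

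The same argument applies to $-z$ and $\overline Q$. An orbit $P\backslash Pw\overline Q\subset Y_-$ satisfies $\pair{\nu}{-wz}\ge-t-\eta_{\max}>-t_-$. Hence $f$ vanishes on $Y_-$.

The support $C$ of $f$ is therefore compact and disjoint from $Y_+\cup Y_-$. It is also stable under $K_+$. Take $k$ large, as in Lemma \ref{lem:git}. If $Pg\in C$ and $n\in K_+$, then $Pgn\gamma^k\notin C$. Hence
$$\lambda_+^kf(g)=\delta_Q(\gamma)^{-k/2}\int_{K_+}f(gn\gamma^k)\,dn=0.$$
So $f$ vanishes on its support, which contradicts $f\ne0$.
\end{proof}

\section{Lifting eigenvectors from Whittaker quotients}\label{sec:lift}

We use the notation of Subsection \ref{sec:GW}, with $z$ centralizing the triple. In the next proposition the representation need not be admissible, and the orbit need not be maximal.

\begin{prop}\label{prop:lift}
Let $\pi$ be a representation of $G$. If $\gamma$ has an eigenvector in $\pi_\cO$, then $\pi$ contains a two-sided eigenvector for $z$ with $\lambda_+\lambda_-=q^{\kappa(y,z)}$.
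\end{prop}

\subsection{Some compact open subgroups and their characters}
Choose a lattice $\Lambda_\fv\subset\fv$ which is \emph{graded}, that is, the sum of its intersections with the joint eigenspaces of $h$ and $z$. Since $\omega$ embeds $\fu$ in the dual of $\fv$,
$$\Lambda_\fu=\{X\in\fu:\omega(X,\Lambda_\fv)\subset\fo\}$$
is a graded lattice in $\fu$. For a large integer $m$, put
$$\Lambda=\varpi^{4m}\Lambda_\fu\oplus\varpi^{6m}\Lambda_\fv,\qquad K=\exp\Lambda,\qquad U_m=\exp(\varpi^{4m}\Lambda_\fu).$$
We write $O(\varpi^k)$ for an element of $\varpi^k\Omega$, where $\Omega$ is a compact subset of $\g$ or of $F$ which does not depend on $m$.

Brackets of elements of $\Lambda$ are $O(\varpi^{8m})$, so $[\Lambda,\Lambda]\subset\varpi^m\Lambda$ for large $m$. By the Campbell--Hausdorff formula, $K$ is then a compact open subgroup, and $\exp(\Lambda\cap\mathfrak s)$ is a subgroup for each subalgebra $\mathfrak s$. By successive approximation,
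\begin{equation}\label{eq:prod}
K=\exp(\Lambda')\exp(\Lambda'')\quad\text{for any decomposition of $\fo$-modules }\Lambda=\Lambda'\oplus\Lambda''.
\end{equation}
The same holds for the subgroups $\exp(\Lambda\cap\mathfrak s)$.

For $X=X_\fu+X_\fv\in\Lambda$, set
$$\theta(\exp X)=\psi\bigl(\varpi^{-10m}\beta(X)\bigr),\qquad\beta(X)=B(y,X)-\tfrac12\omega(X_\fu,X_\fv).$$
The quadratic term only matters when $p=2$; compare \cite{Va}. Let $\psi_m$ be the character $\exp X\mapsto\psi(\varpi^{-10m}B(y,X))$ of $U_\cO$. Let $K_+$, $K_0$, $K_-$ be the exponentials of the parts of $\Lambda$ of positive, zero and negative $z$-weight.

\begin{lemma}\label{lem:char}
For large $m$, $\theta$ is a character of $K$. It equals $\psi_m$ on $U_m$, and it is trivial on $\exp(\varpi^{6m}\Lambda_\fv)$, on $K_+$ and on $K_-$.
\end{lemma}

\begin{proof}
For $X,X'\in\Lambda$, the logarithm of $\exp X\exp X'$ is $X''=X+X'+\frac12[X,X']+O(\varpi^{12m})$. Since $\omega$ vanishes on $\fu$ and on $\fv$, we have, up to $O(\varpi^{12m})$,
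$$\beta(X'')-\beta(X)-\beta(X')=\tfrac12\bigl(\omega(X,X')-\omega(X_\fu,X'_\fv)-\omega(X'_\fu,X_\fv)\bigr)=\omega(X_\fv,X'_\fu).$$
This lies in $\varpi^{10m}\fo$, so $\theta$ is a character. On $\fu$ we have $\beta=B(y,\cdot)$, and on $\fv$ we have $\beta=0$. Finally, $y$ has $z$-weight zero, so $\beta$ vanishes on $\mathrm{Lie}(N)$ and on $\mathrm{Lie}(\overline N)$.
\end{proof}

Let $e=\int_K\theta(k)^{-1}\pi(k)\,dk$. Denote by $\pi^\flat$ the space of vectors fixed by the set $\exp(\varpi^{6m}\Lambda_\fv)$. Put
$$c_+=q^{-\sum_{j<0}|j|\dim\fu(j)},\qquad c_-=q^{-\sum_{j>0}j\dim\fu(j)}.$$

\begin{lemma}\label{lem:exchange}
For large $m$, the following hold.
\begin{enumerate}
\item If $v\in\pi^\flat$, then $ev=\int_{U_m}\psi_m(u)^{-1}\pi(u)v\,du$.
\item If $v$ and $\pi(\gamma^{\pm1})v$ lie in $\pi^\flat$, then $e\,\pi(\gamma^{\pm1})\,ev=c_\pm\,e\,\pi(\gamma^{\pm1})v$.
\item If $f\in e\pi$, then $e\,\pi(\gamma^{\pm1})f=\int_{K_\pm}\pi(n\gamma^{\pm1})f\,dn$.
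\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $K'$ be the stabilizer of $v$ in $\ker\theta$. The function $k\mapsto\theta(k)^{-1}\pi(k)v$ factors through $K/K'$. By \eqref{eq:prod} and Lemma \ref{lem:char}, $U_m$ acts transitively on $K/K'$. So the averages over $K$ and over $U_m$ agree.

(2) We treat $\gamma$; the case of $\gamma^{-1}$ is symmetric. Put $v'=\pi(\gamma)v$ and $U'=\gamma U_m\gamma^{-1}$. Since $\gamma$ preserves $\psi_m$, part (1) gives
\begin{equation}\label{eq:int}
e\,\pi(\gamma)\,ev=\int_{U'}\psi_m(u)^{-1}\,e\,\pi(u)v'\,du.
\end{equation}
For $u\in U'\cap U_m$ the integrand is $ev'$.

Now let $u=\exp X\in U'\setminus U_m$. Then $X=O(\varpi^{4m})$ and $X\notin\varpi^{4m}\Lambda_\fu$. By the definition of $\Lambda_\fu$, there is $Y\in\varpi^{6m}\Lambda_\fv$ with $\psi(\varpi^{-10m}\omega(X,Y))\ne1$. We have
$$\Ad(u)Y=Y+[X,Y]+O(\varpi^{14m}),\qquad[X,Y]=O(\varpi^{10m}).$$
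Hence $\Ad(u)Y\in\Lambda$ and $\beta(\Ad(u)Y)=\omega(X,Y)+O(\varpi^{14m})$. Thus $k=u\exp(Y)u^{-1}$ lies in $K$ and $\theta(k)\ne1$. As $v'\in\pi^\flat$, the element $k$ fixes $\pi(u)v'$. Therefore $e\,\pi(u)v'=0$.

So \eqref{eq:int} equals $[U':U'\cap U_m]^{-1}ev'$. The exponential carries a Haar measure of $\fu$ to one of $U_\cO$, and $\Ad(\gamma)$ is multiplication by $\varpi^j$ on $\fu(j)$. The index is therefore $c_+^{-1}$.

(3) The element $\gamma$ centralizes $K_0$, and $\gamma^{-1}K_-\gamma\subset K_-$. Hence the group $K_0K_-$ acts on $\pi(\gamma)f$ by $\theta$. Since $K=K_+\cdot K_0K_-$ and $\theta$ is trivial on $K_+$, the formula for $\gamma$ follows. The other one is symmetric.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lift}}
Let $v\in\pi$ map to an eigenvector of $\gamma$ in $\pi_\cO$, with eigenvalue $\xi\in\C^\times$. Let $\check h$ be the cocharacter with derivative $h$, and put $g_m=\check h(\varpi^{-5m})$. This element commutes with $\gamma$ and acts on $\g_i$ by $\varpi^{-5mi}$. Consequently:
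\begin{itemize}
\item the lattices $\Ad(g_m)(\varpi^{6m}\Lambda_\fv)$ are contained in $\varpi^m\Lambda_\fv$, and so shrink to $0$;
\item the groups $g_mU_mg_m^{-1}$ contain $\exp(\varpi^{-m}\Lambda_\fu)$, and so exhaust $U_\cO$;
\item $\psi_m(u)=\psi_\cO(g_mug_m^{-1})$ for $u\in U_\cO$.
\end{itemize}
Take $m$ large and put $v_m=\pi(g_m^{-1})v$. By the first point, $v_m$ and $\pi(\gamma^{\pm1})v_m$ lie in $\pi^\flat$. By Lemma \ref{lem:exchange}(1), every $v'$ in the span of $v$ and $\pi(\gamma^{\pm1})v$ satisfies
\begin{equation}\label{eq:avg}
\pi(g_m)\,e\,\pi(g_m^{-1})v'=\int_{g_mU_mg_m^{-1}}\psi_\cO(u)^{-1}\pi(u)v'\,du.
\end{equation}
The right side has the same image in $\pi_\cO$ as $v'$. Taking $v'=v$ shows that $f=ev_m$ is non-zero.

The vectors $v'=\pi(\gamma^{\pm1})v-\xi^{\pm1}v$ have image zero in $\pi_\cO$. By the second point, the right side of \eqref{eq:avg} vanishes for them when $m$ is large. Thus $e\,\pi(\gamma^{\pm1})v_m=\xi^{\pm1}f$. Parts (3) and (2) of Lemma \ref{lem:exchange} now give
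$$\int_{K_\pm}\pi(n\gamma^{\pm1})f\,dn=e\,\pi(\gamma^{\pm1})\,ev_m=c_\pm\xi^{\pm1}f.$$
The groups $K_\pm$ fix $f$ by Lemma \ref{lem:char}, and $\gamma^{\pm1}K_\pm\gamma^{\mp1}\subset K_\pm$ because $\Lambda$ is graded. So $f$ is a two-sided eigenvector. By \eqref{eq:delta} and \eqref{eq:kappa},
$$\lambda_+\lambda_-=\delta_Q(\gamma)^{-1}c_+c_-=q^{\|\g\|/2-\|\fu\|}=q^{\kappa(y,z)}.$$
This proves the proposition.\qed

\section{Proof of the injectivity theorem}\label{sec:proof}

\subsection{Linear groups}

\begin{proof}[Proof of Theorem \ref{thm:torsion}]
By Proposition \ref{prop:lift}, $I_P^G(\tau_\nu)$ contains a two-sided eigenvector with $\lambda_+\lambda_-=q^{\kappa(y,z)}$. Proposition \ref{prop:ineq} gives the inequality. For the last assertion, a $\C[\gamma^{\pm1}]$-module with torsion contains an eigenvector, and \eqref{eq:pos} excludes this when $\eta=0$ and $z$ is not central.
\end{proof}

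\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $I=I_P^G(\tau_\nu)$.

(1) Let $\cO\in\WF(\pi)$, and suppose that some $y\in\cO$ lies in the Lie algebra of a proper Levi subgroup $L'$. Choose the triple in $\mathrm{Lie}(L')$. Let $z$ be a cocharacter of the split center of $L'$ which is not central in $G$. After conjugation, $z$ takes values in $A_0$. By Theorem \ref{thm:MW}, $\pi_\cO$ is non-zero and finite-dimensional, so it contains an eigenvector of $z(\varpi)$. By exactness $\pi_\cO\subset I_\cO$. This contradicts Theorem \ref{thm:torsion}.

(2) The module $I$ has finite length. Write its socle as a sum $\pi_1\oplus\dots\oplus\pi_r$ of irreducible representations, and choose $\cO_i\in\WF(\pi_i)$. These orbits are distinguished by (1). By Theorem \ref{thm:MW}, the socle carries a $(U_{\cO_i},\psi_{\cO_i})$-equivariant linear form which is non-zero on $\pi_i$ and zero on the other summands. By exactness, it extends to an equivariant form on $I$. These forms define a map $I\to\bigoplus_i\Ind_{U_{\cO_i}}^G(\psi_{\cO_i})$. It is injective on the socle, hence injective.
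\end{proof}

\begin{rmk}
There are finitely many nilpotent orbits, and the proof of (1) uses one cocharacter for each. By Theorem \ref{thm:torsion}, Theorem \ref{thm:main} therefore remains true when $\nu$ is within a fixed positive distance of the closed chamber. This distance does not depend on $\tau$.
\end{rmk}

\subsection{Covering groups}
Let $\widetilde G\to G$ be a topological central extension by a finite group of order $n_0$. It splits canonically over unipotent subgroups, and it splits over some compact open subgroup. The Geometric Lemma and Casselman's criterion hold for $\widetilde G$ \cite{BJ}, as does Theorem \ref{thm:MW}. The space $\cX$ is unchanged. It remains to lift the group elements used above.

First, let $\widetilde\gamma$ be the $n_0$-th power of a lift of $z(\varpi)$. It is central in $\widetilde L$, since the commutator of that lift with an element of $\widetilde L$ is central of order dividing $n_0$. We replace $z$ by $n_0z$ and $\gamma$ by $\widetilde\gamma$. This multiplies both sides of the inequality of Theorem \ref{thm:torsion} by $n_0$. Any lift of $g_m\in L$ commutes with $\widetilde\gamma$.

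Next, for $X$ nilpotent or close to $0$, we replace $\exp X$ by the $n_0$-th power of any lift of $\exp(X/n_0)$. This map is equivariant under conjugation. It agrees with the canonical splitting on unipotent subgroups, and near the identity with any given splitting over a compact open subgroup. So $K$, $K_\pm$ and $U_m$ lift compatibly for large $m$, and the identity $u\exp(Y)u^{-1}=\exp(\Ad(u)Y)$ is preserved.

With these conventions all the preceding proofs apply to $\widetilde G$ without change. This completes the proof of Theorem \ref{thm:main}.

\subsection{Inner forms and covers of the general linear group}
Let $D$ be a central division algebra of dimension $d^2$ over $F$. A representation of $GL_n(D)$, or of a cover, is \emph{generic} if it has non-zero coinvariants for a non-degenerate character of the upper triangular unipotent subgroup. We write $\nu=(s_1,\dots,s_k)$ for the twist by $|\mathrm{Nrd}|^{s_i}$ on the $i$-th block of $M$.

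\begin{cor}\label{cor:typeA}
Let $G$ be $GL_n(D)$ or a finite central cover of it. Let $\tau$ be irreducible and tempered, and assume that $s_i-s_j>-d$ for all $i<j$. Then every irreducible subrepresentation $\pi$ of $I_P^G(\tau_\nu)$ is generic.
\end{cor}

\begin{proof}
Let $\cO\in\WF(\pi)$ have Jordan blocks of sizes $n_1\ge\dots\ge n_r$ over $D$. If $r=1$, then $\pi$ is generic by Theorem \ref{thm:MW}. Suppose that $r\ge2$. Let $z$ act with weight $1$ on the last block and with weight $0$ on the others. Then $\kappa(y,z)=(r-1)n_rd^2$.

Take $\nu_0=(\max_{j\ge i}s_j)_i$, which is dominant. The coordinates of $\eta=\nu-\nu_0$ lie in $(-d,0]$. Each $\pair{\eta}{wz}$ is $d$ times a sum of $n_r$ such coordinates, so $\operatorname{osc}(\eta,z)<n_rd^2$. Since $\pi_\cO$ is non-zero and finite-dimensional, this contradicts Theorem \ref{thm:torsion}.
\end{proof}

\begin{example}
The trivial representation of $GL_2(D)$ embeds in $|\mathrm{Nrd}|^{-d/2}\times|\mathrm{Nrd}|^{d/2}$. So the bound $-d$ cannot be improved. With $y=0$ and $\eta=\nu$, this example gives equality in Theorem \ref{thm:torsion}.
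\end{example}

\section{Classical groups}\label{sec:classical}

\subsection{The setting}
Let $G_n$ be $Sp_{2n}(F)$ or the split group $SO_{2n+1}(F)$. Genericity refers to a fixed Whittaker datum. We write $\times$ and $\rtimes$ for parabolic induction. For $\rho$ a unitary cuspidal representation of a general linear group and $a-b\in\Z_{\ge0}$, let $\delta_\rho[a,b]$ be the irreducible subrepresentation of $\rho|\cdot|^a\times\rho|\cdot|^{a-1}\times\dots\times\rho|\cdot|^b$. We call it a \emph{segment}, with \emph{top} $\rho|\cdot|^a$, \emph{bottom} $\rho|\cdot|^b$ and \emph{center} $(a+b)/2$. It lies on the \emph{line} $\{\rho|\cdot|^{a+j}\}_{j\in\Z}$. This line is self-dual exactly when $\rho\cong\rho^\vee$ and $2a\in\Z$.

Unlinked segments commute under $\times$ \cite{Ze}. So in a standard module we may order the segments by decreasing $a_i$ instead of by decreasing center. We identify $\rho$ with its Langlands parameter, and write $S_r$ for the irreducible $r$-dimensional representation of $SL_2(\C)$.

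Let $\chi=\rho|\cdot|^x$ with $x>0$. The product $\chi^m$ of $m$ copies of $\chi$ is irreducible. As in \cite[Section 3]{AM}, $D_\chi^{(m)}(\pi)$ denotes the coefficient of $\chi^m$ in the semisimplified Jacquet module of $\pi$ for the relevant maximal parabolic subgroup. We call $\pi$ \emph{$\chi$-reduced} if $D_\chi^{(1)}(\pi)=0$. Jacquet modules of induced representations are computed by Tadi\'c's formula \cite{Ta}.

We use the following known facts. In the last two, $\tau$ is irreducible and tempered with parameter $\phi$.
\begin{enumerate}[label=(F\arabic*)]
\item A representation induced from an irreducible one has exactly one generic composition factor if the inducing representation is generic, and none otherwise \cite{Ro1}.
\item The generic composition factor of a generic standard module is a subrepresentation \cite{Han,Di,So}.
\item The representation $\delta_\rho[c,-c]\rtimes\tau$ is irreducible, unless $\rho\boxtimes S_{2c+1}$ is self-dual of the type of $\phi$ and does not occur in $\phi$. In that case it is the sum of two non-isomorphic tempered representations with parameter $\phi\oplus(\rho\boxtimes S_{2c+1})^{\oplus2}$ \cite{Ar,MT}.
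\item Let $\chi=\rho|\cdot|^x$ lie on a self-dual line, with $x>0$. Let $m$ be the multiplicity of $\rho\boxtimes S_{2x+1}$ in $\phi$. If $m=0$, then $\tau$ is $\chi$-reduced. If $\tau$ is generic, then $D_\chi^{(m)}(\tau)=\tau'$ and $\tau\hookrightarrow\chi^m\rtimes\tau'$. Here $\tau'$ is the generic tempered representation whose parameter $\phi'$ is obtained from $\phi$ by changing each $\rho\boxtimes S_{2x+1}$ into $\rho\boxtimes S_{2x-1}$ \cite{At1,At2}.
\end{enumerate}
By (F1) and (F2), a generic standard module satisfies injectivity if and only if its socle is irreducible. To prove irreducibility of socles we use a familiar multiplicity one argument; see for instance \cite[Section 3]{AM}.

\begin{lemma}\label{lem:SI}
Let $\Sigma$ be a representation of a general linear group, all of whose composition factors have the same cuspidal support, and let $\Pi$ be a representation of $G_{n'}$. Assume that each has finite length and an irreducible socle of multiplicity one. Assume also that one of the following holds:
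\begin{enumerate}[label=(\alph*)]
\item $\Sigma=\chi^r$ and $\Pi$ is $\chi$-reduced;
\item $\Sigma$ is supported on a line $\ell\ne\ell^\vee$, and the cuspidal support of $\Pi$ avoids $\ell\cup\ell^\vee$.
\end{enumerate}
Then $\Sigma\rtimes\Pi$ has an irreducible socle.
\end{lemma}

\begin{proof}
Consider the part of the Jacquet module of $\Sigma\rtimes\Pi$ whose first factor has the cuspidal support of $\Sigma$. In both cases, Tadi\'c's formula shows that it is $\Sigma\boxtimes\Pi$. So $\soc\Sigma\boxtimes\soc\Pi$ occurs exactly once in this Jacquet module. By Frobenius reciprocity, it occurs in the Jacquet module of every non-zero subrepresentation of $\Sigma\rtimes\Pi$. Hence there is only one irreducible subrepresentation.
\end{proof}

\subsection{Condition (J) is necessary}
Suppose that (J) fails. Among the segments violating it, choose $\delta=\delta_\rho[a,-c]$ with the smallest center. A segment of $I$ linked to $\delta$ and of smaller center would be $\delta_\rho[a',b']$ with $c<-b'<a'<a$, and it would violate (J) too. So there is none, and $I\cong\Sigma\times\delta\rtimes\tau$, where $\Sigma$ is the product of the other segments. By (F1), it suffices to find a non-generic irreducible subrepresentation of $\delta\rtimes\tau$. We use the argument behind the construction of discrete series in \cite{MT}.

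By (F3) and (F1), $\delta_\rho[c,-c]\rtimes\tau=\tau_+\oplus\tau_-$ with $\tau_-$ not generic. Put $\delta_0=\delta_\rho[a,c+1]$. Then
$$\delta\rtimes\tau\hookrightarrow\Pi:=(\delta_0\rtimes\tau_+)\oplus(\delta_0\rtimes\tau_-).$$
By (F4), $\tau_\pm$ are $\rho|\cdot|^x$-reduced for $x=c+1,\dots,a$. Tadi\'c's formula then shows that $\delta_0\boxtimes\tau_-$ occurs exactly once in the Jacquet module of $\Pi$. It already occurs in that of $\delta\rtimes\tau$, so it does not occur in that of $\Pi/(\delta\rtimes\tau)$.

Let $\pi_-$ be an irreducible subrepresentation of $\delta_0\rtimes\tau_-$. It is not generic, and its Jacquet module contains $\delta_0\boxtimes\tau_-$. Its image in $\Pi/(\delta\rtimes\tau)$ is therefore zero, that is, $\pi_-\subset\delta\rtimes\tau$.

\subsection{Condition (J) is sufficient}
Assume (J). We show by induction on $n$ that $I$ has an irreducible socle. This is clear if there is no segment.

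\subsubsection*{First case: some segment lies on a line $\ell\ne\ell^\vee$}
Write $\tau=\Sigma_0\rtimes\tau_1$, with $\Sigma_0$ tempered and supported on $\ell$, and with the cuspidal support of $\tau_1$ avoiding $\ell\cup\ell^\vee$. Let $\Pi$ be the standard module formed from $\tau_1$ and the segments not on $\ell\cup\ell^\vee$. It satisfies (J) and has smaller rank.

For a segment $\delta$ on $\ell^\vee$, we have $\delta\rtimes\tau_1\cong\delta^\vee\rtimes\tau_1$. Indeed, the standard intertwining operator is the restriction of a product of rank one operators for cuspidal data. These are all bijective, because each involves either two different lines, or a line which is not self-dual together with a generic cuspidal representation of some $G_{n'}$ \cite{Sh}.

We apply this to the segments on $\ell^\vee$, one at a time, starting with the smallest center. Segments on different lines commute. So we obtain $I\cong\Sigma\rtimes\Pi$, where $\Sigma$ is a product of segments on $\ell$ with non-increasing centers. By Corollary \ref{cor:typeA}, the socle of $\Sigma$ is its generic composition factor. The same holds for $\Pi$ by induction. Lemma \ref{lem:SI}(b) concludes this case.

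\subsubsection*{Second case: all segments lie on self-dual lines}
Let $x=\max a_i>0$, and let $\chi=\rho|\cdot|^x$ be the top of one of the segments. Write $I=\Delta\times R\rtimes\tau$, where $\Delta$ is the product of the $r\ge1$ segments with top $\chi$, and $R$ is the product of the others. No segment of $R$ has top $\chi$ or bottom $\chi^\vee$. Let $m$, $\tau'$ and $\phi'$ be as in (F4). We claim that
\begin{equation}\label{eq:claim}
R\rtimes\tau\hookrightarrow\chi^m\times R\rtimes\tau'.
\end{equation}

This is trivial if $m=0$. Otherwise, consider the direct summand of the Jacquet module of $R\rtimes\tau$ whose first factor has the cuspidal support of $\chi^m$. Only one term of the Geometric Lemma contributes to it, so by (F4) it is isomorphic to $\chi^m\boxtimes(R\rtimes\tau')$. The projection onto this summand defines a map as in \eqref{eq:claim}, and $D_\chi^{(m)}$ vanishes on the kernel of that map.

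By induction, the socle of $R\rtimes\tau$ is its generic composition factor $\pi_0$. By (F4) and (F1), $\pi_0$ is also the generic composition factor of $\chi^m\times R\rtimes\tau'$. The latter is a standard module because $x$ is maximal. By (F2), $\pi_0$ embeds in it, so $D_\chi^{(m)}(\pi_0)\ne0$. Thus the kernel does not contain the socle, and \eqref{eq:claim} follows.

Each $\delta_\rho[x,b]$ commutes with $\chi$ and embeds in $\chi\times\delta_\rho[x-1,b]$. Together with \eqref{eq:claim}, this gives
\begin{equation}\label{eq:emb}
I\hookrightarrow\chi^{r+m}\rtimes I',\qquad I'=\Delta'\times R\rtimes\tau',
\end{equation}
where $\Delta'$ is the product of the shortened segments $\delta_\rho[x-1,b]$, the empty ones being omitted. By Tadi\'c's formula and (F4), $I'$ is $\chi$-reduced.

It remains to check that $I'$ is a standard module satisfying (J). The segments of $R$ on the line of $\chi$ have top exponent at most $x-1$, so the order of the factors is correct. Since $x+b$ is a positive integer, each shortened segment has non-negative center.

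A shortened segment of center zero equals $\delta_\rho[x-1,1-x]$. It contains the other segments of $I'$ on its line, so we can move it next to $\tau'$. If $\rho\boxtimes S_{2x-1}$ has the type of $\phi$, then (J) applied to $\delta_\rho[x,1-x]$ shows that it occurs in $\phi'$. In every case, (F3) shows that $\delta_\rho[x-1,1-x]\rtimes\tau'$ is irreducible, and we absorb the segment into the tempered part. This only enlarges $\phi'$.

For the remaining segments, let $\rho_i\boxtimes S_{2x'+1}$ be the summand of $\phi$ provided by (J). If it is $\rho\boxtimes S_{2x+1}$, the segment comes from $\Delta$, and $\rho\boxtimes S_{2x-1}\subset\phi'$ serves for the shortened segment. Otherwise the same summand occurs in $\phi'$ and still serves. So $I'$ satisfies (J).

By induction, the socle of $I'$ is its generic composition factor. By Lemma \ref{lem:SI}(a) and \eqref{eq:emb}, the socle of $I$ is irreducible. This proves Theorem \ref{thm:classical}.\qed

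\begin{rmk}
Condition (J) concerns one segment at a time. For these groups, $I$ therefore satisfies injectivity if and only if each corank one module $\delta_{\rho_i}[a_i,b_i]\rtimes\tau$ does. The group $SO_{2n+1}$ has a single regular nilpotent orbit. So whenever (J) fails for it, the embedding of Theorem \ref{thm:main} requires a distinguished orbit which is not regular.
\end{rmk}

\end{document}
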